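\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{trace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Spectral sparsification in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph with $n$ vertices, $m$ edges and arbitrary positive weights.
A $(1\pm\eps)$-sparsifier of $G$ is a reweighted subgraph $\tilde G$ whose
Laplacian satisfies
$$(1-\eps)\,x^TL_Gx\le x^TL_{\tilde G}x\le(1+\eps)\,x^TL_Gx\qquad\text{for all }x.$$
We show that a sparsifier with $O(n\log n/\eps^2)$ edges can be computed in $O(m)$
time, for every graph and every $\eps$. Koutis, Levin and Peng obtained this
running time for graphs with more than about $n\log^{10}n/\eps^2$ edges.

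We also show that a sparsifier of the optimal size $O(n/\eps^2)$ can be computed
in $O(m+n\log^{10}n)$ time. This bound does not depend on $\eps$, whereas earlier
nearly-linear time constructions of this size pay a polynomial in $1/\eps$.
Both algorithms are randomized and succeed with high probability.
\end{abstract}

\section{Introduction}

A sparsifier lets an algorithm work on a small graph in place of a large one. The
saving is real only if the small graph is cheap to find, so the time to construct
a sparsifier matters as much as its size. Bencz\'ur and Karger \cite{BK} showed how
to preserve all cuts with $O(n\log n/\eps^2)$ edges. Spielman and Teng \cite{ST11}
introduced the stronger spectral notion, and Spielman and Srivastava \cite{SS}
matched the size $O(n\log n/\eps^2)$ by sampling with effective resistances.

Koutis, Levin and Peng \cite{KLP} studied how fast this size can be reached. Up to
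powers of $\log\log n$, they gave an $O(m\log^2n)$ time algorithm for general
graphs, and their main theorem gives the time $O(m+n\log^{10}n/\eps^2)$. The latter
is linear once the graph is dense enough. To our knowledge, linear time for all
weighted graphs was not known even for cut sparsifiers, where Forster and de Vos
\cite{FdV} obtain $O(m\min\{\alpha(n)\log(m/n),\log n\})$.

A second line of work concerns the size. Batson, Spielman and Srivastava \cite{BSS}
proved that $O(n/\eps^2)$ edges suffice, which is optimal. Lee and Sun \cite{LS}
reached this size in time $m(\log n/\eps)^{O(1)}$. Jambulapati, Reis and Tian
\cite{JRT} reduced the dependence on $\eps$ to about $\eps^{-7/2}$. The best bound we
know of is Vaughn's \cite{Vau}, namely
$O(\eps^{-3}[m\log^2n+n\log^3n(\log\log n)^4])$. None of these is nearly linear when
$\eps$ is polynomially small.

We improve on both lines. Our first algorithm (Theorem~\ref{th:linear}) removes
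the density hypothesis from the theorem of \cite{KLP}: it finds a sparsifier with
$O(n\log n/\eps^2)$ edges in $O(m)$ time on every graph.\footnote{As usual, the
input has no isolated vertices. The algorithms may fail with probability
$n^{-\Omega(1)}$. They are stopped if they exceed the stated time, so the time
bounds hold on every run. The hidden constants are large.}
Our second algorithm (Theorem~\ref{th:optimal}) finds a sparsifier with
$O(n/\eps^2)$ edges in $O(m+n\log^{10}n)$ time, whatever the value of $\eps$. Its size
and its time are therefore both optimal if $m\ge n\log^{10}n$, or if
$\eps\le\log^{-5}n$. We do not obtain both optima at once for sparser graphs and
larger $\eps$. There one can run our first algorithm and then Vaughn's. For constant
$\eps$ this gives $O(n)$ edges in $O(m+n\log^3n(\log\log n)^4)$ time.

\subsection*{Applications in numerical algorithms}

For polynomially bounded weights, Jambulapati and Sidford \cite{JS} solve Laplacian
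systems to relative error $\delta$ in expected time
$m(\log\log n)^{O(1)}\log(1/\delta)$. Take a $(1\pm\frac1{10})$-sparsifier from
Theorem~\ref{th:linear} as a preconditioner, and apply it with their solver at a
small constant accuracy. Each step of Richardson's iteration then reduces the
expected squared error by a constant factor. The total time is
$$O\big((m+n\log n(\log\log n)^{O(1)})\log(1/\delta)\big).$$
The standard reduction extends this to SDD matrices. Thus the number of non-zero
entries needed for a linear time solver falls from $n\log^{10+o(1)}n$ in \cite{KLP}
to $n\log^{1+o(1)}n$.

\section{Overview of our techniques}

\subsection{Brief background on repeated halving}

The leverage of an edge is its weight times its effective resistance. In a graph
with $nD$ edges, most edges have leverage $O(1/D)$. If we can identify a constant
fraction of them, we can delete or double each one at random, at a spectral error of
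$O(\sqrt{\log n/D})$. When this is repeated, both the errors and the running times
form geometric series. Schemes of this kind appear in \cite{KX,Chu,RR}. Our task is
to carry out one round in linear time, and then to remove the $\sqrt{\log n}$.

Effective resistance partitions \cite{AALO,PSZZ} also identify such edges. The
recent construction of Peng, Sachdeva, Zhang and Zhao \cite{PSZZ} does so for
weighted graphs in nearly-linear time. We can afford only constant time per edge.

\subsection{The $O(m)$ time algorithm}

The main step replaces the graph by one with $q$ times fewer vertices and about
the same number of edges. We pick centers, much as in the spanner construction of
\cite{BS}, and move the endpoints of each edge to nearby centers. This may distort
the quadratic form by a factor of $q$. However, the average degree grows by the same
factor, so typical resistances in the new graph are $q$ times smaller. The two
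effects cancel. To return from the centers to an original vertex, we spread current
over many of its edges, which costs only the inverse of its degree.

The step creates parallel edges, and it cannot be applied again to large parallel
classes. Once merged, these classes form a graph of small degree, which we treat with
a linear system solver. The time available is $O(\log^2n)$ per vertex, slightly less
than the method of \cite{KLP} needs. A two-level operator in the style of multigrid
closes the gap.

After a constant number of steps the degree is a large power of $\log n$. In that
regime most resistances are governed by the degrees of the endpoints, a phenomenon
studied for well-connected graphs in \cite{LRH}. The remainder is so small on average
that a randomly shifted grid can bound it, with one comparison per edge.

\subsection{The $O(m+n\log^{10}n)$ time algorithm}

The same decomposition locates the factor $\sqrt{\log n}$: it comes from the
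fluctuation of the weighted degrees. We cancel this fluctuation on a set of reserved
edges. What is left has small covariance, and the inequality of Bandeira, Boedihardjo
and van Handel \cite{BBvH} bounds its norm with no logarithmic loss.

Bansal, Jiang and Meka \cite{BJM} introduced the idea of applying this inequality after
removing a few directions of large covariance. In our setting these directions are
explicit, so no partial coloring has to be computed. Repairing degrees after sampling
is familiar from Eulerian sparsification \cite{CKP,JSSTZ}, and a separate set of
repair edges is used in \cite{PSZZ}.

\section{Background on spectral graph theory and sparsification}

\subsection{Laplacians and effective resistances}

Graphs may have parallel edges, and are \emph{simple} if they have none. The
\emph{degree} of a vertex counts its edges, and $d_u$ denotes its weighted degree.
Let $\chi_u$ be the indicator vector of $u$, and put $b_e=\chi_u-\chi_v$ for
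$e=(u,v)$. The Laplacian is $L=L_G=\sum_ew_eb_eb_e^T$, and $L^+$ is its
pseudoinverse. The effective resistance is
\begin{equation}\label{eq:res}
R^G(u,v)=\sup\{(x_u-x_v)^2: x^TLx\le1\}.
\end{equation}
It satisfies the triangle inequality. It does not increase when weights are raised
or vertices are identified. With $a_e=\sqrt{w_e}\,L^{+/2}b_e$, the \emph{leverage} of
$e$ is $w_eR^G(e)=\|a_e\|^2$. The matrix $\sum_ea_ea_e^T$ is the projection onto the
range of $L$, so the leverages sum to less than the number of vertices.

We count arithmetic operations and comparisons on reals at unit cost, and take integer
parts only of polynomially bounded numbers. Logarithms are to base $2$. We may assume
that $n$ exceeds any fixed constant, since otherwise $G$ is its own sparsifier.
Auxiliary graphs have $N$ vertices, where $n/\log^{O(1)}n\le N\le O(n)$; we pad them with
isolated vertices when necessary. There are $O(\log n)$ randomized steps in all. Each
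succeeds with probability $1-n^{-\Omega(1)}$, and we do not repeat this in the
statements. Parallel edges can be grouped or merged in linear time by radix sort.

\subsection{Solvers, embeddings and sparsifiers}

\begin{lemma}\label{lem:known}
The following hold for a connected graph with $N$ vertices, $M$ edges and
Laplacian $L$.
\begin{enumerate}
\item[(a)] \textup{(\cite{KMP}; see \cite[Lemmas 3.3 and 3.4]{KLP}.)} In
$M\log^{1+o(1)}n$ time we can find a spanning tree $T$, a number
$\kappa=\log^{2+o(1)}n$, and a symmetric operator within a constant factor of
$(L+\kappa L_T)^+$ that can be applied in $O(M)$ time.
\item[(b)] \textup{(Random projection \cite{SS}.)} Given a symmetric operator $Z$,
with $O(\log n)$ applications of $Z$ and $O(M\log n)$ further time we can find a matrix
$Y$ with $O(\log n)$ rows such that $\|Yy\|^2$ is within a factor $2$ of $y^TZLZy$,
for each of $n^{O(1)}$ vectors $y$ fixed in advance.
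\item[(c)] \textup{(\cite{SS}; \cite[Section 4]{KLP}.)} In $O(M\log^3n)$ time we can
find such a $Y$ with $\|Yy\|^2$ within a constant factor of $y^TL^+y$, for each of
$n^{O(1)}$ fixed vectors $y$ in the range of $L$.
\item[(d)] \textup{(\cite[Theorem 6.6]{KLP}.)} For $1/\gamma\le\log^{O(1)}n$, a
$(1\pm\gamma)$-sparsifier with $O(N\log n/\gamma^2)$ edges can be found in
$O(M+N\log^{10+o(1)}n/\gamma^2)$ time.
\item[(e)] \textup{(\cite[Theorem 1]{Vau}.)} A $(1\pm\gamma)$-sparsifier with
$O(N/\gamma^2)$ edges can be found in
$O(\gamma^{-3}[M\log^2n+N\log^3n(\log\log n)^4])$ time.
\end{enumerate}
\end{lemma}

To use these results on a disconnected graph, we first chain its components by
bridges. This raises degrees by at most two, and leaves $y^TL^+y$ unchanged for $y$ in
the range of $L$. Deleting the bridges from a sparsifier gives a sparsifier of the
original graph, because any $x$ can be shifted on each component so that no bridge
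carries energy.

We also use preconditioned Chebyshev iteration (see \cite{ST14}). If
$A^+/\kappa\preceq Z\preceq A^+$, then $O(\sqrt\kappa\log(1/\theta))$ multiplications
by $A$ and $Z$ apply a symmetric operator that lies between $(1-\theta)A^+$ and $A^+$.

\subsection{Random matrices}

\begin{lemma}\label{lem:matrix}
Let $X_1,X_2,\ldots$ be a finite family of real symmetric $N\times N$ matrices. Put
$$\sigma^2=\Big\|\sum_iX_i^2\Big\|,\qquad
\nu^2=\sup\Big\{\sum_i\tr(X_iM)^2: M=M^T,\ \|M\|_F\le1\Big\}.$$
Let $s$ be a vector of independent uniform signs.
\begin{enumerate}
\item[(a)] $\Pr[\|\sum_is_iX_i\|\ge t]\le2N\exp(-t^2/2\sigma^2)$.
\item[(b)] If $c=As$ for a fixed matrix $A$ with $\|A\|=O(1)$, then with high
probability $\|\sum_ic_iX_i\|=O(\sigma+\nu\log^{3/2}n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the bound for Rademacher series in \cite{Tropp}. For (b), let
$F(c)=\|\sum_ic_iX_i\|$, and let $g,g'$ denote standard Gaussian vectors. The theorem of
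\cite{BBvH} states that $\E F(g')=O(\sigma+\nu\log^{3/2}N)$. Jensen's inequality,
used twice, gives
$$\E F(As)\le\sqrt{\pi/2}\;\E F(Ag)\le\sqrt{\pi/2}\;\|A\|\,\E F(g').$$
For the first step, condition on the signs of $g$. For the second, note that
$\|A\|g'$ has the law of $Ag$ plus an independent centered Gaussian vector.
Finally $F(c)\le\|\sum_ic_iX_i\|_F\le\nu\|c\|$, so $s\mapsto F(As)$ is convex and
$O(\nu)$-Lipschitz. It therefore exceeds its mean by $t$ with probability at most
$\exp(-\Omega(t^2/\nu^2))$ \cite[Theorem 6.10]{BLM}. Take $t=\nu\log^{3/2}n$.
\end{proof}

\subsection{Reducing the range of the weights}

The next lemma is a version of the usual device of contracting much heavier edges
\cite{BK,ST11}.

\begin{lemma}\label{lem:weights}
Let $G$ be simple and $\eps\ge n^{-1/2}$. In $O(m+n\log n)$ time, the computation of a
$(1\pm\eps)$-sparsifier of $G$ reduces to that of a $(1\pm\eps/2)$-sparsifier of a simple
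graph with at most $4n$ vertices, at most $m$ edges, and weights in $[1,n^{O(1)}]$.
The two sparsifiers have the same number of edges.
\end{lemma}

\begin{proof}
Let $U=n^{10}$. Find a maximum weight spanning forest \cite{FT}, sort its edges, and
cut the list into blocks $F_1,F_2,\ldots$ as follows. If $\beta_j$ is the largest
weight outside the earlier blocks, then $F_j$ consists of the remaining edges of
weight above $\beta_j/U$. Thus $\beta_{j+1}\le\beta_j/U$. Assign each edge $e$ of $G$ to
the block $j$ of the lightest edge on its forest path, so that $w_e\le\beta_j$. This
is one lowest common ancestor query in the merge tree of Kruskal's algorithm
\cite{GT}. Discard $e$ if $w_e<\beta_j/U^2$, and otherwise put it in $E_j$.

Form $G_j$ from $E_j$ by contracting $F_1\cup\dots\cup F_{j-2}$, merging parallel
edges and dropping isolated vertices. The contractions are maintained by relabeling
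the smaller side, in $O(n\log n)$ total time. Every vertex of $G_j$ meets
$F_{j-1}\cup F_j$, so there are at most $4n$ vertices in all. Scale $G_j$ by
$U^2/\beta_j$ and sparsify the disjoint union. Undo the scaling, and give the weight
of each surviving edge to one of the edges it came from. Call the result $\tilde E_j$.

Let $x^TL_Gx=1$, and write $\|x\|_J^2$ for the energy of $x$ on an edge set $J$. By its
forest path, a discarded edge has energy at most $n/U$. Let $x^j$ be obtained from $x$
by using, on each component contracted in $G_j$, the value at one of its vertices.
Contracted edges have weight at least $U\beta_j$, so
$(x_u-x^j_u)^2\le n/(U\beta_j)$. Both $E_j$ and $\tilde E_j$ have total weight at most
$2|E_j|\beta_j$, since a sparsifier approximates weighted degrees. Hence
$\sum_j\|x-x^j\|_{J_j}^2\le8mn/U$, both for $J_j=E_j$ and for $J_j=\tilde E_j$. Also
$\|x^j\|^2_{\tilde E_j}$ is within $1\pm\eps/2$ of $\|x^j\|^2_{E_j}$. The triangle
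inequality now gives $\sum_j\|x\|^2_{\tilde E_j}=1\pm\eps/2\pm O(n^{-3})$.
\end{proof}

From now on weights lie in $[1,n^{O(1)}]$. They can then be rounded to powers of two in
constant time each, by table lookup.

\subsection{Splitting and flattening}

An \emph{$(N,D)$-graph} has $N$ vertices, each of degree at most $D$. A graph with $N$
vertices and at most $ND$ edges becomes a $(3N,D)$-graph when its high degree vertices
are \emph{split} into copies. Upper bounds on leverages in the split graph remain valid
in the original. So do inequalities between quadratic forms, as one sees by taking $x$
constant on the copies of each vertex.

\begin{definition}
Let $\tau_u$ be the largest weight at $u$. The edges at $u$ of weight $\tau_u$ are the
\emph{top edges} of $u$. A graph is \emph{$h$-flat} if its weights are powers of two and
every non-isolated vertex has at least $h$ top edges.
\end{definition}

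In a flat graph $d_u\ge h\tau_u$. If $(u,v)$ is a top edge of $u$, then
$\tau_v\ge\tau_u$.

\begin{lemma}\label{lem:flat}
Given an $(N,D)$-graph and an integer $h\ge1$, in $O(ND)$ time we can find weights
$0\le\hat w_e\le w_e$ such that the edges with $\hat w_e>0$ form an $h$-flat graph, and
$\hat w_e>w_e/2$ for all but $hN$ edges.
\end{lemma}

\begin{proof}
Round the weights down to powers of two. For $t=1,2,4,\ldots$, remove the edges of
weight less than $t$, and then remove vertices of degree less than $h$ until none is
left. Let $\tau_u$ be the last $t$ whose round $u$ survives, or $0$ if there is none.
Set $\hat w_e=\min(w_e,\tau_u,\tau_v)$ for $e=(u,v)$.

If $\tau_u>0$, then after round $\tau_u$ the vertex $u$ has at least $h$ edges of weight at
least $\tau_u$ to other survivors. These get weight exactly $\tau_u$, which proves
flatness. An edge removed because of its weight has $\tau_u,\tau_v\ge w_e$, and keeps its
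rounded weight. At most $hN$ edges are removed together with a vertex.
\end{proof}

\section{Certifying edges of low leverage}

In this section $\delta$ and $\eta$ are small positive constants, on which the
$O(\cdot)$ notation may depend. We write $h=\delta D$ and take $\delta$ and $D$ to be
powers of two.

\subsection{Graphs of small degree}

\begin{lemma}\label{lem:small}
Given a simple $(N,q)$-graph, we can compute numbers $\rho_e\ge R^G(e)$ with
$\sum_ew_e\rho_e=O(N)$ in $O(Nq\log^3n)$ time. If $q\le\log^{1/8}n$, then
$O(N\log^2n)$ time suffices.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:known}(c). For the second, add bridges, so that the
graph is connected and has degree at most $q=\log^{1/8}n+2$. Let $M=O(Nq)$ be its number
of edges, and let $t=\lceil\log^{1/3}n\rceil$. We combine two operators.

\medskip\noindent\textbf{A crude inverse.}
Take $T$ and $\kappa$ from Lemma~\ref{lem:known}(a). We have
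$L+tL_T\preceq L+\kappa L_T\preceq(\kappa/t)(L+tL_T)$. Chebyshev iteration therefore
inverts $L+tL_T$ within a constant factor in $O(\sqrt{\kappa/t})$ steps. Since
$L\preceq L+tL_T\preceq(1+t)L$, rescaling gives a symmetric operator $C$ with
$$L^+\preceq C\preceq O(t)L^+,$$
which can be applied in $O(M\sqrt{\kappa/t})$ time.

\medskip\noindent\textbf{An accurate inverse on most vertices.}
Root a maximum weight spanning tree $T_*$ and scan it from the leaves. Whenever the
remaining subtree of a vertex has at least $t^2$ vertices, mark that vertex and cut the
subtree off. The set $U$ of marked vertices is non-empty, $|U|\le N/t^2$, and every
component of $T_*-U$ has fewer than $t^2$ vertices.

Let $x$ vanish on $U$ and let $e=(u,v)$ be an edge. Follow the tree path of $e$ from
each end until it first meets $U$, or in full if it avoids $U$. This writes $x_u-x_v$ as
a sum of at most $2t^2$ differences along tree edges of weight at least $w_e$, each
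touching the component of $u$ or of $v$. A tree edge touches at most one component, and
a component meets at most $t^2q$ edges of $G$. So
$$x^TL_{T_*}x\le x^TLx\le2t^4q\cdot x^TL_{T_*}x.$$
Let $L_F$ be the principal submatrix of $L$ on $F=V-U$. The corresponding submatrix of
$L_{T_*}$ can be inverted on a vector in $O(N)$ time. Chebyshev iteration then gives an
operator $S$ with $(1-1/t)L_F^{-1}\preceq S\preceq L_F^{-1}$, which can be applied in
$O(Mt^2\sqrt q\log t)$ time. We extend $S$ and $L_F^{-1}$ by zeros.

\medskip\noindent\textbf{The combination.}
Let $Z=S+(I-SL)C(I-LS)$. Work on the range of $L$, and write $\bar X=L^{1/2}XL^{1/2}$.
The matrix $L^{1/2}L_F^{-1}L^{1/2}$ is an orthogonal projection whose kernel has
dimension $|U|-1$. Hence $0\preceq\bar S\preceq I$ and
$\|I-\bar S\|_F^2\le|U|+N/t^2\le2N/t^2$. From
$\bar Z=\bar S+(I-\bar S)\bar C(I-\bar S)$ we get
$$\bar Z\succeq\bar S+(I-\bar S)^2\succeq\tfrac34I,\qquad
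\|\bar Z\|_F\le\sqrt N+O(t)\|I-\bar S\|_F=O(\sqrt N).$$
The numbers $w_e\,b_e^TZLZb_e=\|\bar Za_e\|^2$ are thus at least $\frac9{16}\|a_e\|^2$,
and their sum is $\|\bar Z\|_F^2=O(N)$. We estimate them by
Lemma~\ref{lem:known}(b) and multiply by a constant. The time is
$$O\big(M\log n\,(\sqrt{\kappa/t}+t^2\sqrt q\log t)\big)=N\log^{47/24+o(1)}n.\qedhere$$
\end{proof}

\subsection{Graphs with many distinct neighbors}

Let $G$ be an $h$-flat $(N,D)$-graph in which parallel classes have at most $D/Q$ edges,
where $Q\ge\log^3n$. Let $H$ be a $(1\pm Q^{-1/2})$-sparsifier of $G$ with $M_H$ edges.
Ignore isolated vertices, and let $\Delta$ be the diagonal matrix of the weighted degrees
of $G$. We decompose $a_e=p_e+f_e$, where
\begin{equation}\label{eq:decomp}
\Theta=L^{+/2}L_H\Delta^{-1/2},\qquad
p_e=\sqrt{w_e}\,\Theta\Delta^{-1/2}b_e,\qquad
f_e=\sqrt{w_e}\,L^{+/2}(I-L_H\Delta^{-1})b_e.
\end{equation}
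We have $L^+\preceq\frac32L_H^+$ and $L_H\preceq\frac32L\preceq3\Delta$. Together with
$w_e\le d_u/h$ for $e$ at $u$, this gives
\begin{equation}\label{eq:local}
\|\Theta\|^2\le5,\qquad\|p_e\|^2\le10/h,\qquad\sum_ep_ep_e^T\preceq10I.
\end{equation}

\begin{lemma}\label{lem:smooth}
We can find a set containing all but $\eta ND$ edges, each of which satisfies
$$\|f_e\|^2=O\big(1/(D\log^3n)\big),\qquad\text{and hence}\qquad\|a_e\|^2=O(1/D).$$
The time is $O(ND\log n+(N+M_H)\log^3n)$. If $Q\ge\log^5n$, it is
$O(ND+(N+M_H)\log^3n)$.
\end{lemma}

\begin{proof}
We first show that $\sum_e\|f_e\|^2=O(N/Q)$. Let $w(u,v)$ be the total weight between $u$
and $v$. Flatness gives $w(u,v)/d_v\le1/(\delta Q)$, so
$$\|I-\Delta^{-1/2}L\Delta^{-1/2}\|_F^2=\sum_u\sum_{v\ne u}
\frac{w(u,v)}{d_u}\cdot\frac{w(u,v)}{d_v}\le\frac N{\delta Q}.$$
Replacing $L$ by $L_H$ changes this matrix by at most $2Q^{-1/2}$ in operator norm.
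Therefore the eigenvalues $\lambda_i$ of $\Delta^{-1/2}L_H\Delta^{-1/2}$ satisfy
$\sum_i(1-\lambda_i)^2=O(N/Q)$. Put $\Pi=I-L_H\Delta^{-1}$. On the range of $L_H$ we have
$L_H^{+/2}\Pi L_H^{1/2}=I-L_H^{1/2}\Delta^{-1}L_H^{1/2}$, whose eigenvalues are the
$1-\lambda_i$ with $\lambda_i\ne0$. Thus
$$\sum_e\|f_e\|^2=\tr(L\Pi^TL^+\Pi)\le3\tr(L_H\Pi^TL_H^+\Pi)
\le3\sum_i(1-\lambda_i)^2=O(N/Q).$$

Apply Lemma~\ref{lem:known}(c) to $H$ and the vectors $\Pi b_e$, and compute the columns
$z_u\in\mathbb R^k$ of $Y\Pi$, where $k=O(\log n)$. For $e=(u,v)$, the number
$\phi_e=w_e\|z_u-z_v\|^2$ is within a constant factor of $\|f_e\|^2$. Let
$\phi=K/(D\log^3n)$ for a large constant $K$. By Markov's inequality, at most $\eta ND$
edges have $\phi_e>\phi$. Evaluating every $\phi_e$ gives the first time bound.

Now let $Q\ge\log^5n$. For each of the $O(\log n)$ weights $\omega$, take a randomly
shifted cubic grid in $\mathbb R^k$ of side $\sqrt{\phi/(k\omega)}$. Accept $e=(u,v)$ if
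$z_u$ and $z_v$ lie in the same cell of the grid for $w_e$. An accepted edge has
$\phi_e\le\phi$. The probability of rejection is at most $\|z_u-z_v\|_1$ divided by the
side, which is at most $k\sqrt{\phi_e/\phi}$. By Cauchy--Schwarz, the expected number of
rejected edges is
$$O\Big(k\sqrt{ND}\,\sqrt{N/(Q\phi)}\Big)=O(ND/\sqrt K).$$
For large $K$, at most $\eta ND/4$ edges are rejected with probability at least $1/2$.

Draw $O(\log n)$ independent systems of grids. For each, estimate the number of rejected
edges to within $\eta ND/4$ from $O(\log n)$ random edges, and keep the best system. It
rejects at most $\eta ND$ edges with high probability. For each $\omega$, sort the
vertices by cell and number the occupied cells. This takes $O(N\log^3n)$ time in all,
after which an edge is tested by comparing two integers.
\end{proof}

\subsection{Reducing the number of vertices}

\begin{lemma}\label{lem:contract}
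Let $r\ge1$ be a constant integer. Let $D=q\mu$, where $q\ge2/\delta$ and $\mu\le q^r$ are
powers of two. Let $G$ be an $h$-flat $(N,D)$-graph whose parallel classes have at most
$\mu$ edges. In $O(ND)$ time we can construct a graph $G'$, with at most
$4N/(\delta^3q)$ vertices and $(r+1)ND$ edges, that has the following property.

Suppose we are given all but $\delta^2ND$ edges of $G'$, each of leverage $O(1/(Dq))$ in
$G'$. Then in $O(ND)$ time we can find all but $10\delta ND$ edges of $G$, each of
leverage $O(1/D)$ in $G$.
\end{lemma}

\begin{proof}
\textbf{Centers.} Start with no centers. Call a non-isolated vertex \emph{needy} while
fewer than $\mu$ of its top edges lead to centers. Scan the vertices once, and make $v$ a
center if at least $\delta^2h/2$ top edges of currently needy vertices lead to $v$.

A vertex gains at most $\mu$ edges from any one center, so it gains fewer than $2\mu$
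while it is needy. The number of centers is therefore at most
$2\mu N/(\delta^2h/2)=4N/(\delta^3q)$. A vertex that is needy at the end has at least
$h-\mu\ge h/2$ top edges to non-centers, and each non-center receives fewer than
$\delta^2h/2$ such edges. So at most $\delta^2N$ vertices remain needy. Let $E_0$ be the
set of edges with no needy endpoint. It omits at most $\delta^2ND$ edges.

\medskip\noindent\textbf{The graph $G'$.}
At every other non-isolated vertex $u$, fix $\mu$ top edges that lead to centers. Call
them the \emph{legs} of $u$, and index them by the integers modulo $\mu$. List the edges
of $E_0$ at $u$ with parallel edges consecutive, and assign the $j$th one to leg
$j\bmod\mu$. Each leg gets at most $q$ edges, and parallel edges get different legs. Let
$c(e,u)$ be the center at the far end of the leg assigned to $e$ at $u$.

The vertices of $G'$ are the centers. Its edges are of two kinds.
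\begin{itemize}
\item Each $e=(u,v)\in E_0$ has an \emph{image} of weight $w_e$, joining $c(e,u)$ and
$c(e,v)$.
\item For each $u$ with legs, each leg $j$, and each $0\le i<r$ and $0\le s<q$, there is
a \emph{link} of weight $\tau_u$, joining the centers of legs $j$ and $j+sq^i$ of $u$.
\end{itemize}
There are at most $(r+1)ND$ edges. Loops are left out of $G'$. Call an image or a link
\emph{good} if it is a loop or one of the given edges, and \emph{bad} otherwise.

Each edge of $G'$ corresponds to a walk in $G$ of at most three edges, all at least as
heavy as itself. An edge of $G$ is used at most once as the middle of a walk, and at most
$q+2rq$ times as a leg of each of its endpoints. This is at most $7rq$ uses in all. By
Cauchy--Schwarz, $L_{G'}\preceq21rq\,L_G$. Hence \eqref{eq:res} shows that a good image or
link of weight $w$ joins centers at resistance
\begin{equation}\label{eq:good}
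O\big(1/(Dw)\big)\quad\text{in }G.
\end{equation}

\medskip\noindent\textbf{One center for each vertex.}
Suppose $u$ has $B_u$ bad links. Start at a uniformly random leg and, for
$i=0,\ldots,r-1$, follow the link of type $i$ with a uniformly random $s$. Each step uses
a uniform link of its type, so the walk meets a bad link with probability at most
$B_u/(\mu q)$. Since $\mu$ divides $q^r$, the last leg is uniform for every starting leg.
It follows that from some \emph{root} leg, all but $B_u/q$ legs can be reached by at most
$r$ good links. We find such a root in $O(rD)$ time, by counting the good walks from every
leg with dynamic programming over $i$. A breadth-first search finds the legs reached
within $r$ steps. Let $c(u)$ be the center of the root.

Call $e\in E_0$ \emph{sound} if its image is good and both of its assigned legs are
reached. The unreached legs of $u$ carry at most $B_u$ edges, so at most $2\delta^2ND$
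edges of $G$ are not sound. If $e=(u,v)$ is sound, then $\tau_u,\tau_v\ge w_e$,
\eqref{eq:good} and the triangle inequality give
\begin{equation}\label{eq:sound}
R^G(c(u),c(e,v))=O\big(1/(Dw_e)\big),\qquad R^G(c(u),c(v))=O\big(1/(Dw_e)\big).
\end{equation}

\medskip\noindent\textbf{From a vertex to its center.}
Call $u$ \emph{settled} if it has a set $\Phi$ of $h/2$ sound top edges. For
$e=(u,v)\in\Phi$, consider the walk that follows $e$ and then the leg assigned to $e$ at
$v$. It ends at $y_e=c(e,v)$, and both of its edges have weight at least $\tau_u$. Parallel
edges have different legs, so an edge of $G$ occurs at most three times in these walks:
once in $\Phi$, and once as a leg of each endpoint.

Let $x^TL_Gx\le1$, and let $\bar x$ be the average of $x_{y_e}$ over $e\in\Phi$.
Cauchy--Schwarz over the $2|\Phi|$ steps of the walks gives
$(x_u-\bar x)^2\le6/(|\Phi|\tau_u)$. By \eqref{eq:sound} and convexity,
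$(\bar x-x_{c(u)})^2=O(1/(D\tau_u))$. Hence $R^G(u,c(u))=O(1/(D\tau_u))$.

We output the sound edges whose endpoints are both settled. By the last bound and
\eqref{eq:sound}, they have leverage $O(1/D)$. A non-isolated vertex that is not settled
meets more than $h/2$ edges that are not sound, so there are at most $8\delta N$ such
vertices. We therefore omit at most $(2\delta^2+8\delta)ND\le10\delta ND$ edges.
\end{proof}

\section{The $O(m)$ time algorithm}

The three lemmas of the previous section fit into a recursion of constant depth.

\begin{lemma}\label{lem:certify}
Let $\eta>0$ be a constant and $D$ a power of two. Let $G$ have $N$ vertices and at most
$ND$ edges. Suppose that $D\ge\log^2n$, or that $G$ is simple and $D\ge\log n$. In $O(ND)$
time we can find all but $\eta ND$ edges of $G$, each of leverage $O(1/D)$.
\end{lemma}

\begin{proof}
Split $G$ into a $(3N,D)$-graph, and write $N$ for the new number of vertices. Fix a power
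of two $\delta\le\eta/36$. It suffices to omit at most $12\delta ND$ edges. Let
$$q=\begin{cases}
\log^5n&\text{if }D\ge\log^{16}n,\\
\text{the largest power of two at most }\log^{1/8}n&\text{if }\log^2n\le D<\log^{16}n,\\
\text{the smallest power of two at least }\log n&\text{if }D<\log^2n.
\end{cases}$$
Call a parallel class \emph{heavy} if it has more than $\mu=D/q$ edges. In the third case
$G$ is simple and $\mu\ge1$, so no class is heavy. In the other two cases, merging each
heavy class gives a simple graph of degree at most $q$, and Lemma~\ref{lem:small} applies
to it in $O(ND)$ time. Its estimates are upper bounds for resistances in $G$, and
$\sum w_e\rho_e=O(N)$ over the edges in heavy classes. By Markov's inequality, all but
$\delta ND$ of these edges have $w_e\rho_e=O(1/D)$. We output those.

Apply Lemma~\ref{lem:flat} with $h=\delta D$ to the other edges, and let $\hat G$ be the
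flat graph. Except for $\delta ND$ of these edges, the leverage in $G$ is at most twice
the leverage in $\hat G$. It remains to certify all but $10\delta ND$ edges of $\hat G$.

In the first case, Lemma~\ref{lem:known}(d) gives a $(1\pm q^{-1/2})$-sparsifier of
$\hat G$ with $O(N\log^6n)$ edges, in $O(ND+N\log^{15+o(1)}n)=O(ND)$ time. We finish with
Lemma~\ref{lem:smooth}, taking $Q=q$.

In the other cases, apply Lemma~\ref{lem:contract} to $\hat G$ with $r=200$. Its
hypotheses hold for large $n$. Put $A=4\delta^{-3}+r+1$, $N'=\lceil AN/q\rceil$ and
$D'=Dq\ge\log^2n$. The graph $G'$ has at most $N'$ vertices and $N'D'$ edges. We recurse on
it with $\eta'=\delta^2/(2A)$. The recursive call omits at most $\delta^2ND$ edges and
certifies leverage $O(1/(Dq))$ for the rest, as Lemma~\ref{lem:contract} requires.

Each call multiplies $D$ by at least $\frac12\log^{1/8}n$, so the first case is reached
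after a number of calls bounded by an absolute constant. All the parameters $\delta$,
$\eta'$ and $A$ are therefore constants. The product $ND$ grows by a constant factor per
call, and $N$ shrinks by only a polylogarithmic factor overall.
\end{proof}

\begin{theorem}\label{th:linear}
For every graph $G$ with positive weights and every $0<\eps<1$, we can compute a
$(1\pm\eps)$-sparsifier with $O(n\log n/\eps^2)$ edges in $O(m)$ time.
\end{theorem}

\begin{proof}
Merge parallel edges. If $m\le n\log n/\eps^2$, return $G$. Otherwise
Lemma~\ref{lem:weights} applies and takes $O(m)$ time, so we may assume that the weights
are polynomially bounded.

Repeat the following round while the current number $m_i$ of edges exceeds
$Cn\log n/\eps^2$, for a large constant $C$. Let $D$ be the power of two with
$m_i/n\le D<2m_i/n$. Lemma~\ref{lem:certify} with $\eta=1/4$ gives a set $P$ of at least
$m_i/2$ edges of leverage $O(1/D)$. Replace $w_e$ by $(1+s_e)w_e$ for $e\in P$, where the
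$s_e$ are independent signs. Since
$$\sum_{e\in P}(a_ea_e^T)^2\preceq\max_{e\in P}\|a_e\|^2\cdot I,$$
Lemma~\ref{lem:matrix}(a) bounds the relative error of the round by
$\eps_i=O(\sqrt{n\log n/m_i})$. By Hoeffding's inequality, $m_{i+1}\le\frac56m_i$.

There are $O(\log n)$ rounds, so the weights stay polynomially bounded. The total time is
$O(\sum_im_i)=O(m)$. The $\eps_i$ increase geometrically and the last one is
$O(\eps/\sqrt C)$. For large $C$, the product $\prod_i(1\pm\eps_i)$ lies in
$[1-\eps,1+\eps]$.
\end{proof}

\section{Optimal size in $O(m+n\log^{10}n)$ time}

\subsection{A round without logarithmic loss}

\begin{lemma}\label{lem:sharp}
Let $G$ be a simple graph with $n$ vertices and $m\ge n\log^3n$ edges. In
$O(m+n\log^9n)$ time we can compute a $(1\pm O(\sqrt{n/m}))$-sparsifier of $G$ with at most
$5m/6$ edges. Each surviving weight changes by a factor of at most $2$.
\end{lemma}

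\begin{proof}
Let $D$ be the power of two with $m/n\le D<2m/n$. Split $G$ into an $(N,D)$-graph with
$N=3n$, so that $m>ND/6$. Let $\delta=2^{-7}$ and $h=\delta D$, and let $\hat G$ be the flat
graph of Lemma~\ref{lem:flat}, with weights $\hat w_e$. Below, $\tau_u$, $d_u$, $a_e$ and the
decomposition \eqref{eq:decomp} all refer to $\hat G$.

We apply Lemma~\ref{lem:smooth} to $\hat G$ with $\eta=\delta^2$. If $D\le\log^6n$, we take
$Q=\log^3n$ and $H=\hat G$. Otherwise we take $Q=\log^5n$, and obtain $H$ from
Theorem~\ref{th:linear}, with $O(n\log^6n)$ edges. Either way the time is
$O(m+n\log^9n)$. Call the edges returned \emph{smooth}.

\medskip\noindent\textbf{The new weights.}
Call $u$ \emph{usable} if it has at least $h/2$ smooth top edges, and reserve a set $E_u$ of
exactly $h/2$ of them. At most $4\delta N$ non-isolated vertices are not usable. Let $P$
consist of the smooth, unreserved edges that have two usable endpoints and satisfy
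$\hat w_e>w_e/2$. It omits at most $(\delta^2+\delta/2+4\delta+\delta)ND\le ND/12$ edges,
so $|P|\ge m/2$.

Draw independent signs $s_e$ for $e\in P$, and let $\beta_u=\sum_{e\in P,\,e\ni u}s_ew_e$.
Change the weight of $e$ from $w_e$ to $w_e+c_e\hat w_e$, where
$$c_e=\frac{s_ew_e}{\hat w_e}\quad(e\in P),\qquad\qquad
c_e=-\sum_{u:\,e\in E_u}\frac{2\beta_u}{h\tau_u}\quad(e\notin P).$$
Thus the edges of $P$ are deleted or doubled, and with high probability at least $m/6$ are
deleted. An edge of $P$ at $u$ has $w_e<2\tau_u$, so Hoeffding's inequality gives
$|\beta_u|=O(\tau_u\sqrt{D\log n})$ for all $u$. Hence $|c_e|\le1/2$ outside $P$.

The vector $c$ is a linear function $As$ of $s$. For every real vector $s$, Cauchy--Schwarz
gives $\beta_u^2\le4\tau_u^2D\sum_{e\in P,\,e\ni u}s_e^2$, and so
$$\|c\|^2\le4\|s\|^2+2\sum_{u\text{ usable}}\frac h2\Big(\frac{2\beta_u}{h\tau_u}\Big)^2
\le(4+32/\delta)\|s\|^2.$$
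Therefore $\|A\|=O(1)$.

\medskip\noindent\textbf{The weighted degrees.}
Let $\xi_v=\sum_{e\ni v}c_e\hat w_e$. The edges of $E_v$ cancel $\beta_v$ exactly, which
leaves
$$\xi_v=-\frac2h\sum_{u:\,(u,v)\in E_u}\beta_u.$$
Every $u$ in this sum has $\tau_u\le\tau_v$. So $\xi_v$ is a combination of at most $D^2$
independent signs, with coefficients of size at most $8\tau_v/h$. With high probability,
$|\xi_v|=O(\tau_v\sqrt{\log n})=O(d_v\sqrt{\log n}/D)$ for all $v$.

\medskip\noindent\textbf{The spectral error.}
Let $\theta_u$ be the column of $\Theta$ indexed by $u$. For a smooth edge $e=(u,v)$ put
$$X_e=a_ea_e^T-\hat w_e\Big(\frac{\theta_u\theta_u^T}{d_u}
+\frac{\theta_v\theta_v^T}{d_v}\Big).$$
Only smooth edges have $c_e\ne0$, so
\begin{equation}\label{eq:error}
\sum_ec_ea_ea_e^T=\sum_ec_eX_e+\sum_v\frac{\xi_v}{d_v}\,\theta_v\theta_v^T.
\end{equation}
By \eqref{eq:local}, the last sum has norm $O(\sqrt{\log n}/D)$. For the other sum we
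estimate the two parameters of Lemma~\ref{lem:matrix}.

Use $(X+Y)^2\preceq2X^2+2Y^2$ twice, together with $\|\theta_u\|^2\le5$ and
$\sum_{e\ni u}\hat w_e^2\le d_u^2/h$. With sums and maxima taken over smooth edges, we get
$$\sum_eX_e^2\preceq2\max_e\|a_e\|^2\cdot I+\frac{20}h\,\Theta\Theta^T.$$
So $\sigma^2=O(1/D)$.

Next let $M$ be symmetric with $\|M\|_F\le1$. Expanding $p_e^TMp_e$ gives
$$\tr(X_eM)=(a_e+p_e)^TMf_e-\frac{2\hat w_e}{\sqrt{d_ud_v}}\,(\Theta^TM\Theta)_{uv}.$$
By \eqref{eq:local} we have $\sum_e(a_e+p_e)(a_e+p_e)^T\preceq22I$. The squares of the
first terms therefore sum to at most
$$\max_e\|f_e\|^2\sum_e\|M(a_e+p_e)\|^2\le22\max_e\|f_e\|^2=O\big(1/(D\log^3n)\big).$$
In the second terms, $\hat w_e/\sqrt{d_ud_v}\le1/h$, and distinct edges use distinct
entries because the graph is simple. Their squares sum to at most
$4h^{-2}\|\Theta^TM\Theta\|_F^2\le100/h^2$. Since $D\ge\log^3n$, we conclude that
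$\nu^2=O(1/(D\log^3n))$.

Lemma~\ref{lem:matrix}(b) now shows that \eqref{eq:error} has norm $O(1/\sqrt D)$. In other
words, the change in the Laplacian lies between $\pm O(1/\sqrt D)L_{\hat G}$. As
$L_{\hat G}\preceq L_G$, undoing the splitting completes the proof.
\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{th:optimal}
For every graph $G$ with positive weights and every $0<\eps<1$, we can compute a
$(1\pm\eps)$-sparsifier with $O(n/\eps^2)$ edges in $O(m+n\log^{10}n)$ time.
\end{theorem}

\begin{proof}
Merge parallel edges, and return $G$ if $m\le n/\eps^2$. Otherwise apply
Lemma~\ref{lem:weights}. Then apply Lemma~\ref{lem:sharp} repeatedly, as long as the number
of edges exceeds both $Cn/\eps^2$ and $n\log^3n$. After rescaling, the weights remain in
$[1,n^{O(1)}]$ throughout. As in Theorem~\ref{th:linear}, the errors form a geometric
series, and the total error is at most $\eps/3$ for a large constant $C$.

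The rounds with at least $n\log^9n$ edges take $O(m)$ time together. There are
$O(\log\log n)$ further rounds, each of time $O(n\log^9n)$.

If at most $Cn/\eps^2$ edges remain, we are done. If not, then at most $n\log^3n$ edges
remain and $\eps^{-2}\le\log^3n$. Lemma~\ref{lem:known}(e) with $\gamma=\eps/3$ then
finishes in $O(\log^{9/2}n\cdot n\log^5n)$ time.
\end{proof}

\section{Final Remarks}

The natural common strengthening of our two theorems is a sparsifier with $O(n/\eps^2)$
edges in $O(m)$ time for all $m$ and $\eps$. We have proved this only when
$m\ge n\log^{10}n$ or $\eps\le\log^{-5}n$. The obstacle is the range of small degrees.
Lemma~\ref{lem:sharp} needs the remainders $f_e$ to be polylogarithmically shorter than the
typical $a_e$, and Lemma~\ref{lem:contract} gives no such saving. In view of the sparsified
Cholesky framework \cite{KLPSS}, we expect that a full solution would also give a linear
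time Laplacian solver for all graphs. A more modest goal, raised in \cite{JS}, is a solver
that runs in $O(m+n(\log\log n)^{O(1)})$ time at constant accuracy. Our bound misses it by a
factor of $\log n$ in the second term.

\end{document}
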